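\documentclass[10pt]{amsart}

\usepackage{amsfonts,amsthm,amsmath}

\def\ZZ{\mathbb{Z}}
\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{prop}{Proposition}

\title[No Finite Invariant Density for Exponential Maps]{No Finite Invariant Density on the Julia Set of Any Exponential Map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Julia set of an exponential map never carries a finite invariant measure
absolutely continuous with respect to area. Nothing is assumed about the orbit
of the singular value. Hence an integrable invariant density exists on $\CC$
exactly when the map has a Siegel disk.
\end{abstract}

\maketitle

\section{Introduction}
Let $f(z)=\Lambda e^z$ with $\Lambda\in\CC\setminus\{0\}$, and let $J(f)$ be
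its Julia set. By a \emph{pacim} we mean an invariant probability measure which
is absolutely continuous with respect to the Lebesgue measure $\lambda$ of the
plane. Kotus and \'Swi\c{a}tek \cite{KS} showed that Misiurewicz maps, for which
the orbit of the singular value $0$ is bounded and hyperbolic, have no pacim.
Independently, Dobbs and Skorulski \cite{DS} reached the same conclusion when
$J(f)=\CC$, the orbit of $0$ is bounded, and the post-singular set does not
attract almost every orbit. If $0$ escapes fast enough, there is no pacim
because typical points are not recurrent \cite{Ly,R,H}. That reason fails for
some slowly escaping parameters \cite{CHW}. Dobbs \cite[Conjecture~2]{D}
conjectured that no map in the family has a pacim. Siegel disks are an evident
exception, and we prove that they are the only one.

\begin{theo}\label{theo:main}
Let $f(z)=\Lambda e^z$, where $\Lambda\in\CC\setminus\{0\}$ is arbitrary. Every
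pacim of $f$ gives measure zero to $J(f)$. The map $f$ has a pacim if and only
if it has a Siegel disk, and then every pacim is carried by the periodic Siegel
disks.
\end{theo}

For a general parameter the orbit of $0$ may be dense, and a pacim need not be
ergodic or show any expansion. In particular, $f$ could be invertible almost
everywhere, for instance on a hedgehog of positive area. We exclude this for a
larger class of maps.

\begin{theo}\label{theo:inj}
Let $f$ be a transcendental entire function or a polynomial of degree at least
$2$, with finitely many singular values. If $\mu$ is a pacim of $f$ with
$\mu(J(f))=1$, then $f$ is not injective on any set of full $\mu$-measure.
\end{theo}

Lim \cite{Li} proved that such a map is conservative on any forward invariant
measurable subset of $J(f)$ on which it is injective. He asked whether these
sets must have zero area. Theorem~\ref{theo:inj} does not settle that question,
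but it shows that they carry no pacim.

As in \cite{KS,DS}, the non-injective case is ruled out by combining a lower
bound for the density with a non-integrable return time. Here both are obtained
on the space of two-sided orbits, which needs no control of the post-singular
set. The injective case is handled by rescaling return maps at density points.
We use Koebe's theorems and the basic facts of iteration theory found in
\cite{B}, namely the density of repelling cycles in $J(f)$ and the
classification of periodic Fatou components.

Throughout the proof $\mu$ is a pacim with $\mu(J(f))=1$, and $\rho$ is its
density. Invariance means that
$\rho(w)=\sum_{f(z)=w}\rho(z)|f'(z)|^{-2}$ for $\lambda$-almost every $w$. This
gives the following.

\begin{fact}\label{fa:p}
The function $p(z)=\rho(z)\,\rho(f(z))^{-1}|f'(z)|^{-2}$ satisfies $0<p\le1$
$\mu$-almost everywhere. It equals $1$ $\mu$-almost everywhere if and only if
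$f$ is injective on a set of full $\mu$-measure.
\end{fact}

\section{Proof}
We write $B(z,r)$ for an open disk and $\Delta_r=B(0,r)$. Until
Section~\ref{sec:inj} we take $f(z)=\Lambda e^z$ and suppose that
\begin{equation}\label{equ:noninj}
\mu\{p<1\}>0 .
\end{equation}
Let $\hat\mu$ be the natural extension of $\mu$. This is the probability
measure on two-sided orbits $\hat z=(z_n)_{n\in\ZZ}$ which is invariant under
the shift $\hat f$ and gives $z_0$ the distribution $\mu$. Since $f'=f$,
\[ D_n:=|Df^n(z_{-n})|=|z_0z_{-1}\cdots z_{-n+1}|, \qquad D_0=1 . \]

\begin{lem}\label{lem:branch}
Let $z_{-n},\dots,z_0$ be a piece of an orbit and let
$r\sum_{j=1}^nD_j^{-1}\le\frac1{10}$. The branch $g$ of $f^{-n}$ with
$g(z_0)=z_{-n}$ is defined on $B(z_0,r)$, and $\frac12\le D_n|g'|\le2$ there.
\end{lem}
\begin{proof}
Suppose that the branches $g_0=\id,\dots,g_l$, with $l<n$, have been defined and
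satisfy the corresponding bounds. Put $u_j=g_j/z_{-j}-1$. Then
$|u_j|\le2r/D_{j+1}$, so $\sum_{j\le l}|u_j|\le1/5$. Hence
$g_{l+1}=z_{-l-1}+\log(1+u_l)$ is defined, and
$D_{l+1}|g_{l+1}'|=\prod_{j\le l}|1+u_j|^{-1}$ lies in $[\frac12,2]$.
\end{proof}

The next proof starts with a Borel--Cantelli bound in the spirit of \cite{LPS}.

\begin{lem}\label{lem:growth}
For some $K$, the set $Z$ of orbits with $D_n\ge n^2/K$ for all $n\ge1$ has
positive $\hat\mu$-measure.
\end{lem}
\begin{proof}
For $c>0$ let $W_c$ be the set of $w$ with $\rho(w)\ge c$ and
$|w-f^j(0)|\ge c/(j+1)$ for all $j\ge0$. Since $\sum j^{-2}<\infty$, the union
of these sets has full $\mu$-measure. Suppose $f^n(z)=w\in W_c$ with $n\ge1$.
The disk $B(w,c/n)$ misses $0,\dots,f^{n-1}(0)$. So the branch of $f^{-(n-1)}$
taking $w$ to $f(z)$ is univalent on this disk and omits $0$. Its derivative at
$w$ is $f(z)/Df^n(z)$, and the one-quarter theorem yields
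\begin{equation}\label{equ:poly}
|Df^n(z)|\ge c/(4n).
\end{equation}

By the definition of $p$,
\[ D_m^2=\frac{\rho(z_{-m})}{\rho(z_0)}\prod_{j=1}^m p(z_{-j})^{-1}. \]
By (\ref{equ:noninj}) and Birkhoff's theorem, the product grows at least
exponentially on a set of orbits of positive measure. Almost every backward
orbit visits some $W_c$ with a positive limiting frequency. So for every large
$n$ there is $m\in[n/2,n)$ with $z_{-m}\in W_c$. Then $D_m$ is exponentially
large, and $D_n\ge cD_m/(4n)$ by (\ref{equ:poly}). Thus $D_n/n^2\to\infty$ on a
set of positive measure.
\end{proof}

The following lemma adapts the approximation argument of \cite[Lemma~2]{KS} to
a selected family of inverse branches. Compare also \cite{Le}.

\begin{lem}\label{lem:density}
There are a disk $U$ meeting $J(f)$, a set $\Gamma$ of two-sided orbits and
constants $\kappa,c>0$ such that:
\begin{itemize}
\item on $\Gamma$ we have $z_0\in U$ and $D_n\ge\kappa$ for all $n\ge1$,
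\item $\hat\mu(\Gamma\cap\{z_0\in A\})\ge c\lambda(A)$ for every Borel set
$A\subset U$.
\end{itemize}
\end{lem}
\begin{proof}
Choose a disk $U$ of diameter $1/(20K)$ with $\hat\mu(Z\cap\{z_0\in U\})>0$. It
meets $J(f)$ because $\mu(U)>0$. By Lemma~\ref{lem:branch}, each orbit in
$Z\cap\{z_0\in U\}$ determines a branch $g$ of $f^{-n}$ on $U$. It satisfies
$|g'|\le2K/n^2$ and $\sup|g'|\le4\inf|g'|$. Let $G_n$ be the family of these
branches. Their images are pairwise disjoint, and $f\circ g\in G_{n-1}$ for
$g\in G_n$.

Let $\Gamma$ consist of the orbits with $z_{-n}\in\bigcup_{g\in G_n}g(U)$ for
all $n$. It contains $Z\cap\{z_0\in U\}$, and the first claim holds with
$\kappa=1/(2K)$. The numbers $\nu_n(A)=\sum_{g\in G_n}\mu(g(A))$ decrease to
$\nu(A):=\hat\mu(\Gamma\cap\{z_0\in A\})$.

Take a continuous $\varphi\ge0$ with compact support and
$\int|\rho-\varphi|\,d\lambda<\epsilon$. Put $m_g=\inf_{g(U)}\varphi$. The
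diameters of the sets $g(U)$ tend to $0$ uniformly, so
$\sum_{g\in G_n}\int_{g(U)}(\varphi-m_g)\,d\lambda\to0$. Therefore
\begin{align*}
\nu_n(A)+\epsilon\ge\sum_{g\in G_n}m_g\lambda(g(A))
&\ge\frac{\lambda(A)}{16\lambda(U)}\sum_{g\in G_n}m_g\lambda(g(U))\\
&\ge\frac{\lambda(A)}{16\lambda(U)}\bigl(\nu_n(U)-\epsilon-o(1)\bigr).
\end{align*}
Let $n\to\infty$ and then $\epsilon\to0$. Since $\nu(U)>0$, the second claim
follows.
\end{proof}

\subsection{Return times}
For a point $w$ write $w_n=f^n(w)$ and $d_n=|Df^n(w)|$. Call a time $n\ge1$
\emph{free} for $w$ if $w_n\in U$ and $d_n\ge\kappa d_i$ for all $0\le i<n$. If
an orbit through $w$ is in $\Gamma$ at $n$ steps after $w$, then $n$ is free.

Fix a large number $M$ and put $N=\lfloor e^{M/4}\rfloor$. Call $n\ge1$ a
\emph{jump} if $d_n\ge e^Md_i$ for all $0\le i<n$. At a jump
$|w_n|=d_n/d_{n-1}\ge e^M$, so a jump is not free. Define
\[ T=\bigcup_{j=0}^N\bigl\{z:\ e^{-2M}<|f(z)Df^j(0)|<e^{2M}\bigr\}. \]
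Whatever the orbit of $0$ does, $T$ is a union of $N+1$ vertical strips of
width $4M$.

\begin{lem}\label{lem:jump}
Let $n$ be a jump with $w_n\notin T$. Then no time after $n$ is free, up to the
next jump or the time $n+N$, whichever comes first.
\end{lem}
\begin{proof}
Put $x=w_{n+1}$ and $t_i=|xDf^i(0)|$. For $0\le i\le N$, either
$t_i\le e^{-2M}$ or $t_i\ge e^{2M}$. Let $j$ be the first index of the second
kind, or $j=N$ if there is none. We claim that
\[ \tfrac12\le|Df^i(y)/Df^i(0)|\le2\qquad\text{for } |y|\le|x|,\ i\le j. \]
If this holds for all indices $l<i$, then
$|f^l(y)-f^l(0)|\le2t_l\le2e^{-2M}$ for those indices. As
$Df^i(y)/Df^i(0)=\exp\sum_{l<i}(f^l(y)-f^l(0))$ and $2Ne^{-2M}<\log2$, it holds
for $i$ too.

It follows that $d_{n+1+i}/d_n=|xDf^i(x)|\in[t_i/2,2t_i]$ for $i\le j$. For
$i<j$ this ratio is below $\min(\kappa,1)$, so $n+1+i$ is not free. If
$t_j\ge e^{2M}$, then $n+1+j$ is a jump.
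\end{proof}

\begin{prop}\label{prop:long}
Let $M$ be large enough, and let $B$ be a disk of radius $1$ on which
$|f|\ge e^M$. The points of $B$ with no free time in $[1,N]$ fill at least half
of its area.
\end{prop}
\begin{proof}
Time $1$ is a jump for every $w\in B$. By Lemma~\ref{lem:jump}, a point with a
free time in $[1,N]$ lies in one of the sets
\[ F_n=\{w\in B:\ n\text{ is a jump and }w_n\in T\},\qquad1\le n\le N. \]
Let $w\in F_n$. Lemma~\ref{lem:branch} applies to $w_0,\dots,w_n$ with radius
$R=e^M/(10N)$. The image of the resulting branch $g$ contains $B(w,r)$, where
$r=R/(4d_n)\le1$. Hence
\[ \lambda(F_n\cap B(w,r))\le\lambda\bigl(g(T\cap B(w_n,R))\bigr)
\le4d_n^{-2}\cdot2R\cdot4M(N+1)\le C\,\frac{MN}{R}\,r^2 \]
with an absolute constant $C$. By Vitali's lemma, $F_n$ is covered by such
disks for which the concentric disks $B(w,r/5)$ are disjoint. The latter lie in
a disk of radius $2$, so $\sum r^2\le100$. Altogether,
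$\sum_n\lambda(F_n)=O(MN^3e^{-M})$, which tends to $0$ as $M\to\infty$.
\end{proof}

\begin{prop}\label{prop:noninj}
Assumption (\ref{equ:noninj}) is impossible.
\end{prop}
\begin{proof}
Take $x_0$ large, $x_{m+1}=|\Lambda|e^{x_m}$, and
$Q_m=\{x_m\le\Re z\le x_m+1,\ |\Im z|\le\pi\}$. Then $f(Q_m)\supset Q_{m+1}$, so
some orbit runs through $Q_0,Q_1,\dots$ in turn. By Montel's theorem the
iterates of $U$ omit at most one point. Hence there is $w\in U$ with
$\Re w_n\to+\infty$ and $\Im w_n$ bounded. Eventually $|w_{n+1}|\ge|w_n|^2$, so
$d_n=O(|w_n|^2)$, $n\le|w_n|$ for large $n$, and $\sum_{i<n}d_i/d_n\to0$.

For large $n$, Lemma~\ref{lem:branch} gives a branch $g$ of $f^{-n}$ from
$B=B(w_n,1)$ into $U$ with $|g'|\ge1/(2d_n)$. Apply
Proposition~\ref{prop:long} to $B$ with $M=\Re w_n+\log|\Lambda|-1$, and let
$A$ be the image under $g$ of the set it provides. By Lemma~\ref{lem:density},
\[ \hat\mu(\Gamma\cap\{z_0\in A\})\ge c'|w_n|^{-4}, \]
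where $c'>0$ does not depend on $n$. These orbits avoid $\Gamma$ at the times
$n+1,\dots,n+N$.

Let $\Gamma_N$ be the set of orbits in $\Gamma$ which do not return to $\Gamma$
within $N$ steps. Its first $N$ shifts are disjoint, so
$\hat\mu(\Gamma_N)\le1/N$. Each orbit in $\Gamma\cap\{z_0\in A\}$ lies in
$\Gamma_N$ at its last visit to $\Gamma$ during $[0,n]$. Hence
$c'|w_n|^{-4}\le(n+1)/N$. This fails for large $n$, since $N$ is comparable to
$e^{|w_n|/4}$.
\end{proof}

\subsection{The injective case}\label{sec:inj}
Now let $f$ be as in Theorem~\ref{theo:inj}, with set $S$ of singular values and
$s=\#S$. The iterate $f^n$ is a covering over the complement of
$P_n=\bigcup_{0\le j<n}f^j(S)$, and $\#P_n\le sn$. Suppose, contrary to the
theorem, that $p=1$ almost everywhere. On a forward invariant set
$E\subset J(f)$ of full $\mu$-measure we then have $0<\rho<\infty$ and
\begin{equation}\label{equ:cocycle}
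\rho(z)=\rho(f^n(z))\,|Df^n(z)|^2\qquad\text{for all }n\ge0 .
\end{equation}
The theorems of Lebesgue, Egorov and Birkhoff provide sets
$E\supset E_0\supset E_1\supset E_2$ of positive measure and constants
$c_0,\theta>0$ with these properties:
\begin{itemize}
\item $E_0$ is bounded, $c_0\le\rho\le2c_0$ on $E_0$, and
$r^{-2}\int_{B(z,r)}|\rho-\rho(z)|\,d\lambda\to0$ as $r\to0$, uniformly for
$z\in E_0$;
\item $\#\{0\le j<n:\ f^j(z)\in E_0\}\ge\theta n$ for all $z\in E_1$ and
$n\ge1$;
\item $E_2$ is compact and has no periodic points, and
$\lambda(E_1\cap B(z,r))/(\pi r^2)\to1$ as $r\to0$, uniformly for $z\in E_2$.
\end{itemize}

\medskip
\paragraph{\bf Frames.}
A \emph{frame} is a sequence of maps $A_k(w)=w_k+r_kw$ with
$r_k\in\CC\setminus\{0\}$, $r_k\to0$ and $\dist(w_k,E_2)=O(|r_k|)$. If $E_2$ is
replaced by $E_0$, we speak of a \emph{weak frame}. In a given frame or weak
frame we write $f_k=A_k^{-1}\circ f\circ A_k$. Up to a constant factor, the
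functions $\rho\circ A_k$ are densities $\rho_k$ of $f_k$-invariant measures
$\mu_k$ with $\rho_k\to1$ in $L^1_{\rm loc}$.

Convergence of holomorphic maps is always locally uniform, and we pass to
subsequences without changing notation. An \emph{isometry} is a map
$w\mapsto aw+b$ with $|a|=1$. We often use the following consequence of Koebe's
theorem. A sequence of maps which is eventually univalent on each compact
subset of a domain $V$ is normal, provided that its values and derivatives are
bounded along a sequence of points converging in $V$.

\begin{lem}\label{lem:iso}
If, in a weak frame, $f_k^{n_k}$ converges on a domain to a holomorphic function
$\gamma$, then $\gamma$ is an isometry.
\end{lem}
\begin{proof}
Invariance gives $\mu_k(B)\le\mu_k(f_k^{n_k}(B))$ for every disk $B$, so
$\gamma$ is not constant. On a small disk where $\gamma$ is univalent, both
$\rho_k$ and $\rho_k\circ f_k^{n_k}$ tend to $1$ in measure. Thus
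(\ref{equ:cocycle}) gives $|\gamma'|=1$.
\end{proof}

\begin{lem}\label{lem:ret}
Suppose that in a frame $f_k^{N_k}$ converges on a domain $V$. Let
$0\le j_k\le N_k$, and let $f_k^{j_k}(x_k)$ be bounded for some points
$x_k\to x\in V$. Then a subsequence of $f_k^{j_k}$ converges on $V$ to an
isometry.
\end{lem}
\begin{proof}
The limit of $f_k^{N_k}$ is an isometry. So $f_k^{N_k}$, and with it
$f_k^{j_k}$, is eventually univalent on compact subsets of $V$. Let $B$ be a
small disk about $x$. If $Df_k^{j_k}(x_k)\to\infty$ along a subsequence, then
$f_k^{j_k}(B)$ eventually covers any given $\Delta_L$. In that case
$f_k^{N_k-j_k}(\Delta_L)\subset f_k^{N_k}(B)$, so
$\mu_k(\Delta_L)\le\mu_k(f_k^{N_k}(B))$. This is false for large $L$. Hence the
sequence is normal, and Lemma~\ref{lem:iso} applies.
\end{proof}

\begin{lem}\label{lem:ext}
Let $H_k$ be entire functions which are coverings over the complements of
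finite sets $\Sigma_k$. Suppose that the number of points of $\Sigma_k$ in each
fixed disk is bounded. If $H_k$ converges to an isometry on some disk, then it
does so on $\CC$.
\end{lem}
\begin{proof}
We may assume that the limit is the identity and that $\Sigma_k$ converges
locally to a discrete closed set $\Sigma$. On some disk there are inverse
branches of $H_k$ which tend to the identity. Continue them along a finite
chain of disks whose closures miss $\Sigma$. On each disk they are univalent,
so by induction along the chain they tend to the identity. Every point outside
$\Sigma$ is reached by such a chain, so $H_k\to\id$ near every such point. The
maximum principle on large circles missing $\Sigma$ completes the proof.
\end{proof}

The finiteness of $S$ is exploited mainly in the next lemma. Part (b) combines
a rescaling of Wiman--Valiron type with a version of Fatou's argument that an
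attracting petal captures a singular orbit.

\begin{lem}\label{lem:first}
Suppose that in a frame $f_k^{N_k}\to\gamma$ on a disk $\Delta$ centered at
$0$, where $N_k\ge1$ and $\gamma(0)=0$. Suppose also that
$|f_k^j(0)|\ge\epsilon>0$ for all $0<j<N_k$. Then, along a subsequence:
\begin{itemize}
\item[(a)] $f_k^{N_k}\to\gamma$ on $\CC$;
\item[(b)] if $\gamma=\id$, there are positive $\sigma_k\to0$ such that
$(f_k^{N_k}-\id)/\sigma_k$ converges on $\CC$ to a non-zero polynomial of degree
at most $1$.
\end{itemize}
\end{lem}
\begin{proof}
Fix $\delta<\epsilon/5$ with $\Delta_{5\delta}\subset\Delta$. For large $k$,
\begin{equation}\label{equ:disj}
\text{the sets } f_k^j(\Delta_\delta),\ 0\le j<N_k,\text{ are pairwise disjoint.}
\end{equation}
Indeed, suppose that $f_k^i(x)=f_k^j(y)$ with $i<j$ and $x,y\in\Delta_\delta$.
Then $f_k^{j-i}$ takes $f_k^{N_k}(y)\in\Delta_{2\delta}$ to
$f_k^{N_k}(x)\in\Delta_{2\delta}$. By Lemma~\ref{lem:ret},
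$|f_k^{j-i}(0)|\le4\delta+o(1)<\epsilon$, which is excluded.

\smallskip
\emph{Part (a).} Choose $x_k\in\Delta_{\delta/2}$ with $A_k(x_k)\in E_1$, and
put $y_j=f_k^j(x_k)$. For at least $\theta N_k$ indices $j<N_k$ we have
$A_k(y_j)\in E_0$. For these, $\frac12\le|Df_k^j(x_k)|^2\le2$ by
(\ref{equ:cocycle}), so $f_k^j(\Delta_\delta)\supset B(y_j,\delta/12)$. By
(\ref{equ:disj}) these points $y_j$ are $\delta/12$-separated. Hence the sum of
$(1+|v-y_j|)^{-3}$ over them is at most a constant $C(\delta)$, for every
$v\in\CC$. Since $\#P_{N_k}\le sN_k$, one of these indices, $j=j_k$, satisfies
\[ \sum_{v\in A_k^{-1}(P_{N_k})}(1+|v-y_j|)^{-3}\le sC(\delta)/\theta . \]
For this $j$ define
\[ \psi_k(w)=f_k^j(w)-y_j,\qquad\chi_k(w)=f_k^{N_k-j}(w+y_j),\qquad
H_k=\psi_k\circ\chi_k . \]
Thus $H_k$ is the $N_k$-th iterate in the weak frame obtained by moving the
origin to $y_j$. We may assume that $\psi_k$ converges on $\Delta$ to a
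univalent map $\psi$. As $\chi_k\circ\psi_k=f_k^{N_k}$, near $\psi(0)$ we have
$\chi_k\to\gamma\circ\psi^{-1}$ and $H_k\to\psi\circ\gamma\circ\psi^{-1}$. By
Lemmas~\ref{lem:iso} and~\ref{lem:ext}, $H_k$ converges on $\CC$ to an isometry.
Its factor $\chi_k$ is then univalent on larger and larger disks, and so
converges on $\CC$ to a non-constant affine map. The relation
$f_k^{N_k}\circ\chi_k=\chi_k\circ H_k$ now proves (a).

\smallskip
\emph{Part (b).} Put $X_k=f_k^{N_k}-\id$ and
$\|X_k\|_L=\sup_{\Delta_L}|X_k|$. Then $X_k\not\equiv0$, and $X_k\to0$ on
$\CC$. It suffices to show that $\|X_k\|_L/\|X_k\|_1$ is bounded for every
$L>1$. For then we can take $\sigma_k=\|X_k\|_1$ and assume that
$X_k/\sigma_k\to Y\not\equiv0$ on $\CC$. By the convergence of Euler's scheme,
for small $t>0$ the $\lfloor t/\sigma_k\rfloor$-th iterates of $f_k^{N_k}$
converge on $\Delta_1$ to the time-$t$ map of $\dot w=Y(w)$. This map is an
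isometry by Lemma~\ref{lem:iso}, so $Y$ has degree at most $1$.

Suppose then that $\|X_k\|_L/\|X_k\|_1\to\infty$. Choose $M_k\to\infty$ with
$(L+1)^{M_k}<\|X_k\|_L/\|X_k\|_1$. Let $u_k$ maximize
$|X_k(u)|(L+1-|u|)^{M_k}$ over $|u|\le L+1$. The choice of $M_k$ forces
$1<|u_k|<L+1$. Put
\[ \ell_k=\frac{L+1-|u_k|}{M_k}\cdot\frac{u_k}{|u_k|}\longrightarrow0 . \]
Locally uniformly in $w$, maximality gives
\[ \left|\frac{X_k(u_k+\ell_kw)}{X_k(u_k)}\right|
\le\left(1-\frac{\Re w+o(1)}{M_k}\right)^{-M_k}\longrightarrow|e^w| . \]
The left side equals $1$ at $w=0$, so $X_k(u_k+\ell_kw)/X_k(u_k)\to e^w$. In
particular, $X_k(u_k)/\ell_k\sim X_k'(u_k)\to0$. Use the coordinate $w$ given by
$u=u_k+\ell_k(w+i\vartheta_k)$, with a suitable $\vartheta_k\in[0,2\pi)$. In it
$f_k^{N_k}$ becomes
\[ F_k(w)=w-h_k(e^w+o(1)),\qquad h_k>0,\quad h_k\to0 . \]
The iterates of $F_k$ therefore approximate the flow $\phi_t$ of
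$\dot w=-e^w$, for which $e^{-\phi_t(w)}=e^{-w}+t$. Each line $\RR+2\pi il$,
$l\in\ZZ$, is invariant under this flow for $t\ge0$. Let
$n_k=\lfloor1/h_k\rfloor$.

We claim that for each $l$ there are points $v_l\to2\pi il$ which represent
points of $P_{n_kN_k}$. Otherwise, along a subsequence, $F_k^{n_k}$ is a
covering over a fixed disk $B$ centered at $2\pi il$. For large real $x$ we
have $\phi_1(x+2\pi il)\in B$, and $F_k^{n_k}\to\phi_1$ near $x+2\pi il$. The
local inverses of $F_k^{n_k}$ extend univalently to $B$. They converge there to
a holomorphic function $g$ with $e^{-g(w)}=e^{-w}-1$. This is impossible at the
center of $B$.

Let $I_k$ be the set of $j\in[0,N_k)$ for which $f_k^j(\Delta_{L+2})$ meets
$\Delta_{L+2}$. By (a) and Lemma~\ref{lem:ret}, the maps $f_k^j$ with
$j\in I_k$ are uniformly close to isometries on $\Delta_{L+2}$ for large $k$.
Comparing areas in (\ref{equ:disj}) gives $\#I_k\le q$, with $q$ independent of
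$k$.

Among $v_0,\dots,v_{sq}$, some $q+1$ points lie on the orbit of one singular
value, at times less than $n_kN_k$. Let $v$ be the earliest of them. Each of
the $q+1$ points is reached from $v$ after $aN_k+j$ steps, with $0\le a<n_k$
and $0\le j<N_k$. The point $F_k^a(v)$ stays bounded, so in the coordinate $u$
it lies in $\Delta_{L+2}$. Hence $j\in I_k$. Two of the points, say $v_l$ and
$v_{l'}$, must share the value of $j$, and then $v_{l'}=F_k^a(v_l)$ for some
$0\le a<n_k$. But $F_k^a(v_l)$ remains close to the line $\RR+2\pi il$, and
$l'\ne l$. This contradiction proves (b).
\end{proof}

\begin{lem}\label{lem:nofix}
Suppose that in a frame $f_k^{N_k}$ converges on a disk $\Delta$ centered at
$0$. Then $0$ cannot be the unique fixed point of $f_k^{N_k}$ in $\Delta$ for
every $k$.
\end{lem}
\begin{proof}
Suppose it is. Let $n_k$ be the least period of $w_k=A_k(0)$. Since $E_2$ is
compact and has no periodic points, $n_k\to\infty$. By Lemma~\ref{lem:ret},
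$|Df^{n_k}(w_k)|\to1$. Let $R_k$ be the largest radius such that $f^{n_k}$ is
univalent on $B(w_k,R_k)$. Let $\delta_k$ be the distance from $w_k$ to the rest
of its cycle. Both are at least a constant times $|r_k|$; for $\delta_k$ this
follows from uniqueness of the fixed point.

We have $R_k\to0$. Otherwise a subsequence of $f^{n_k}$ would be bounded on a
fixed disk centered in $E_2\subset J(f)$, and such a disk contains a repelling
periodic point. Thus $w_k+R_kw$ is a frame, and in it the $n_k$-th iterates
converge on $\Delta_1$. If $\delta_k/R_k$ were bounded below along a
subsequence, Lemma~\ref{lem:first}(a) would make $f^{n_k}$ univalent on
$B(w_k,2R_k)$. Hence $\delta_k/R_k\to0$.

In the frame $w_k+\delta_kw$, the maps $f_k^{n_k}$ therefore converge on $\CC$
to an isometry. They fix $0$ and a point of the unit circle, so the limit is
the identity. The polynomial given by Lemma~\ref{lem:first}(b) then has two
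distinct zeros, which is absurd.
\end{proof}

By Hurwitz's theorem and a bounded translation of the frame,
Lemma~\ref{lem:nofix} has two consequences. A limit of iterates in a frame
cannot be a non-trivial rotation about a point of the domain of convergence.
And the polynomial in Lemma~\ref{lem:first}(b) is a non-zero constant.

\begin{lem}\label{lem:exist}
There are $z_k\in E_2$, integers $N_k\to\infty$ and positive numbers
$r_k,\eta_k\to0$ such that $|f^{N_k}-\id|\le\eta_kr_k$ on $B(z_k,r_k)$.
\end{lem}
\begin{proof}
For small $r$, partition $E_2$ into $O(r^{-2})$ pieces by a square grid of side
$r$. Let $n=\lceil M/r^2\rceil$. In each piece, the points which do not return
to it within $n$ steps have $\mu$-measure at most $1/n$. Fix $M$ so that these
measures add up to at most $\mu(E_2)/4$ for all small $r$.

Since $r^2\#P_n$ is bounded, we can also fix $\epsilon$ and $C$, independent of
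$r$, so that
\begin{equation}\label{equ:goody}
\dist(y,P_n)\ge\epsilon r,\qquad\sum_{v\in P_n}(1+|v-y|/r)^{-3}\le C
\end{equation}
for all $y\in E_2$ outside a set of $\mu$-measure at most $\mu(E_2)/4$. For the
second condition use Chebyshev's inequality. The first return map to each piece
preserves $\mu$. So there are $z\in E_2$ and $1\le N\le n$ such that
$y=f^N(z)$ lies in the same piece as $z$ and satisfies (\ref{equ:goody}).

Let $r=r_k\to0$ and use the frame $z_k+r_kw$. The branch of $f^{-N_k}$ taking
$y_k$ to $z_k$ is univalent on $B(y_k,\epsilon r_k)$. By (\ref{equ:cocycle}),
the modulus of its derivative at $y_k$ lies in $[\frac12,2]$. So we may assume
that $f_k^{N_k}$ converges near $0$. By Lemmas~\ref{lem:iso}
and~\ref{lem:ext} it converges on $\CC$ to an isometry, and this is a
translation by Lemma~\ref{lem:nofix}. Multiplying $r_k$ by factors which tend
to infinity slowly enough gives the required inequality. Finally,
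$N_k\to\infty$ because $E_2$ is compact and has no periodic points.
\end{proof}

\paragraph{\bf Proof of Theorem~\ref{theo:inj}.}
Take the data of Lemma~\ref{lem:exist}. Fix $r_0>0$ so small that $E_1$ meets
$B(w,R/2)$ whenever $R\le r_0$ and $\dist(w,E_2)\le2R$. For a given $k$, call a
disk $B(w,R)$ \emph{admissible} if
\[ R\le r_0,\qquad|w-z_k|\le2R,\qquad
|f^{N_k}-\id|\le\eta_kR\ \text{ on }B(w,R). \]
Let $B(w_k,R_k)$ be an admissible disk of maximal radius. Then $R_k\to0$.
Otherwise a subsequence of $f^{N_k}$ would tend to the identity on a disk
meeting $E_1\subset J(f)$, and that disk contains a repelling periodic point.

We work in the frame $w_k+R_kw$ and put $X_k=f_k^{N_k}-\id$, so that
$|X_k|\le\eta_k$ on $\Delta_1$. We may assume that $\sup_B|X_k|/\eta_k$ has a
limit in $[0,\infty]$ for every disk $B$ with rational center and radius. Take
the union of the disks with a finite limit, and let $V$ be its component
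containing $\Delta_1$. By the maximum principle, $V$ contains the inside of
every Jordan curve in $V$. We may also assume that $X_k/\eta_k\to Y$ on $V$. In
particular, $f_k^{N_k}\to\id$ on $V$. We shall prove:
\begin{itemize}
\item[($*$)] $V$ contains a half-plane, at distance at most $1$ from $0$, on
which $Y$ is bounded.
\end{itemize}
This will finish the proof. Indeed, let $L\ge4$ exceed the bound for $|Y|$. The
half-plane contains a closed disk of radius $L$ centered at distance at most
$L+2$ from $0$. For large $k$ it represents an admissible disk of radius
$LR_k$, contrary to maximality.

\medskip
\paragraph{\bf Returns.}
Call $\gamma$ a \emph{return} if $\gamma(V)$ meets $V$ and $\gamma$ is the limit
on $V$ of a subsequence of $f_k^{j_k}$, for some $0\le j_k\le N_k$. Returns are
isometries, and Lemma~\ref{lem:ret} provides their existence. Locally uniformly
on $V$,
\[ X_k\circ f_k^{j_k}=f_k^{j_k}\circ(\id+X_k)-f_k^{j_k}=(\gamma'+o(1))X_k . \]
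So $X_k/\eta_k$ is locally bounded on $\gamma(V)$, whence $\gamma(V)\subset V$
and $Y\circ\gamma=\gamma'Y$. The maps $f_k^{N_k-j_k}$ show that $\gamma^{-1}$ is
a return too. Thus $\gamma(V)=V$. Returns obtained along a common subsequence
commute.

A return with $|\gamma(0)|\le1/4$ is a translation. For suppose it is a
non-trivial rotation about $\zeta$. If $|\zeta|<1$, then $\zeta\in V$. If
$|\zeta|\ge1$, the images of $\Delta_1$ under the powers of $\gamma$ cover the
circle $|w-\zeta|=|\zeta|$, and again $\zeta\in V$. Either way this contradicts
Lemma~\ref{lem:nofix}. Two cases remain.

\medskip
\paragraph{\bf Case 1: every return with $|\gamma(0)|\le1/4$ is the identity.}
Let $I_k$ be the set of $j\in[0,N_k]$ with $|f_k^j(0)|\le1/4$. If
$i_k,j_k\in I_k$, then $f_k^{i_k}$ and $f_k^{j_k}$ tend to the identity, so
$f_k^{i_k+j_k}(0)\to0$. If $i_k+j_k>N_k$, then Lemma~\ref{lem:ret} with
$x_k=f_k^{N_k}(0)$ gives $f_k^{i_k+j_k-N_k}(0)\to0$. Hence for large $k$ the
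set $I_k$ is closed under addition modulo $N_k$. It therefore consists of the
multiples of a divisor $n_k=N_k/m_k$ of $N_k$.

Lemma~\ref{lem:first} applies to $f_k^{n_k}$. Together with
Lemma~\ref{lem:nofix} it gives $f_k^{n_k}=\id+\sigma_k(\beta+o(1))$ on $\CC$,
with a constant $\beta\ne0$. The points $f_k^{in_k}(0)$, $0\le i\le m_k$, lie
in $\overline{\Delta}_{1/4}$, so $X_k(0)=m_k\sigma_k(\beta+o(1))$. Consequently
$m_k\sigma_k|\beta|\le(1+o(1))\eta_k\to0$. Iterating $m_k$ times now yields
$X_k=m_k\sigma_k(\beta+o(1))$ locally uniformly on $\CC$. Thus $V=\CC$ and
$|Y|\le1$, which proves ($*$).

\medskip
\paragraph{\bf Case 2: some return is $w+a$ with $0<|a|\le1/4$.}
Rotate the frame so that $a>0$, and pass to a subsequence along which
$f_k^{i_k}\to w+a$, where $0<i_k<N_k$. From now on every return commutes with
$w+a$, and so is a translation. Also $Y$ has period $a$, and $V$ contains the
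strip $|\Im w|<3/4$. Let $\Omega$ be the largest open horizontal strip in $V$
which contains $\RR$; it may be a half-plane or the plane.

Suppose there is a return $w+b$ with $b\notin\RR$ such that $\Omega+b$ meets
$\Omega$. By maximality $\Omega+b=\Omega$, so $\Omega=\CC$. Then $Y$ is entire
and doubly periodic, hence constant, and ($*$) holds. We may therefore assume
that there is no such return.

We now build a closed curve. Choose $\omega_k\to0$ with
$f_k^{N_k}(\omega_k)=0$. For $0\le j<N_k$ let $c_{k,j}$ be the image under
$f_k^j$ of the oriented segment
\[ [0,f_k^{i_k}(0)]\ \text{ if }j+i_k<N_k,\qquad\qquad
[0,f_k^{i_k}(\omega_k)]\ \text{ otherwise.} \]
Both segments tend to $[0,a]$. The arc $c_{k,j}$ runs from $f_k^j(0)$ to
$f_k^{j'}(0)$, where $j'$ is $j+i_k$ reduced modulo $N_k$. Since $j\mapsto j'$
is a permutation, $c_k=\sum_jc_{k,j}$ is a cycle.

For large $k$, all the maps $f_k^j$ with $j\le N_k$ are univalent on
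$\Delta_{1/2}$. For $w\in\Delta_{1/3}$, apply the estimates of Koebe and Cauchy
to the identity
\[ Df_k^{N_k}(f_k^j(w))=Df_k^{N_k}(w)\,
\frac{Df_k^j(w+X_k(w))}{Df_k^j(w)} . \]
They give $|X_k'|\le C\eta_k$ on $c_k$, with an absolute constant $C$. By the
maximum principle,
\begin{equation}\label{equ:inside}
|X_k'|\le C\eta_k\ \text{ at every point about which $c_k$ has non-zero winding number.}
\end{equation}

Let $\Omega^+$ be the $\frac14$-neighborhood of $\Omega$, and let
$Q\subset\Omega^+$ be compact. Suppose that arcs $c_{k,j_k}$ meet $Q$. By
Lemma~\ref{lem:ret}, a subsequence of $f_k^{j_k}$ tends to an isometry $\gamma$
which maps a point $x\in[0,a]$ into $Q$. Since $B(x,3/4)\subset\Omega$, the set
$\gamma(\Omega)$ meets $\Omega$. So $\gamma$ is a return, and by our assumption
it is a real translation. Consequently, as $k\to\infty$, all arcs of $c_k$ which
meet $Q$ become uniformly $C^1$-close to real translates of $[0,a]$.

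In particular, for large $k$ the cycle $c_k$ crosses the segment from $(a-i)/2$
to $(a+i)/2$ only from left to right. The arc $c_{k,0}$ does cross it. So the
winding numbers of $c_k$ about the two endpoints differ. Along a subsequence,
the winding number about one of them is non-zero. We take this to be $(a+i)/2$,
the other case being symmetric.

Any compact rectangle in $\Omega^+\cap\{\Im w\ge1/2\}$ which contains $(a+i)/2$
misses $c_k$ for large $k$. By (\ref{equ:inside}), $|X_k'|\le C\eta_k$ on it,
and so $X_k/\eta_k$ is bounded on it. Hence $V$ contains
$\Omega^+\cap\{\Im w>1/2\}$. By the maximality of $\Omega$, this means that
$\Omega$ contains the half-plane $\Im w>1/2$, and $|Y'|\le C$ there. Being
periodic, $Y$ is a holomorphic function of $e^{2\pi iw/a}$ in a punctured disk.
It grows at most logarithmically at the puncture, so the singularity is
removable. Thus $Y$ is bounded on $\Im w>1$. This proves ($*$) and
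Theorem~\ref{theo:inj}.\qed

\medskip
\paragraph{\bf Proof of Theorem~\ref{theo:main}.}
Suppose that a pacim of $f(z)=\Lambda e^z$ gives positive measure to $J(f)$.
The Julia set is completely invariant, so the normalized restriction $\mu$ to
$J(f)$ is a pacim. By Proposition~\ref{prop:noninj}, $p=1$ $\mu$-almost
everywhere. By Fact~\ref{fa:p}, this contradicts Theorem~\ref{theo:inj}.

Every pacim is therefore carried by the Fatou set. Almost every point for such
a measure is recurrent and not periodic, and so lies in a periodic Fatou
component. Attracting basins, parabolic basins and Baker domains contain no
points of this kind, and entire functions have no Herman rings. The component
is thus a Siegel disk.

Conversely, suppose that $f$ has a Siegel disk. Transport normalized area on a
round disk to it by the linearizing map, and average this measure over the
cycle. The result is a pacim.\qed

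\end{document}
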